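\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}

\title{Morse elements of automatic groups need not be contracting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit an automatic group, with four generators and four relators, containing a Morse element whose axis has divergence $r^{3/2}$. Adapting an argument of Sisto and Zalloum for injective spaces, we show that Morse lines in biautomatic groups are weakly contracting, which rules out such behaviour. It follows that there is an automatic group that is not quasi-isometric to any biautomatic group, to any CAT(0), injective or hierarchically hyperbolic space, or to any space with a bounded geodesic combing.
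\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Automatic groups and non-positive curvature}
An automatic structure on a group is a family of paths in a Cayley graph, recognised by a finite automaton, that depend in a Lipschitz way on their terminal point. In a biautomatic structure they depend in this way on both endpoints. Both notions are usually regarded as coarse forms of non-positive curvature, and it was asked at the start of the theory whether they define the same class of groups, see \cite[Question 2.5.6]{ECH}, \cite[Remark 6.19]{GS} and the survey \cite{Rees}. This paper is about the large-scale form of that problem: is every automatic group at least \emph{quasi-isometric} to a biautomatic group, or to a space that is non-positively curved in one of the usual metric senses?

The standard obstructions to biautomaticity are algebraic and do not address this. For instance, the non-biautomatic groups of Leary--Minasyan \cite{LM} and Hughes--Valiunas \cite{HV} are CAT(0), and they are quasi-isometric to direct products of hyperbolic groups, which are biautomatic. Bridson \cite{Bri} separated combable groups from bicombable ones, but that does not separate automatic groups from biautomatic ones.

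\subsection*{Morse and contracting directions}
The invariant we use comes from the theorem of Sisto and Zalloum \cite{SZ} that Morse subsets of injective metric spaces are strongly contracting. The same holds in CAT(0) spaces \cite{CS}, and Dru\c{t}u, Spriano and Zbinden recently proved it for quasi-geodesics in any space with a bounded \emph{geodesic} combing \cite[Section 1.4]{DSZ26}. Strong contraction is not preserved by quasi-isometries, but it implies \emph{weak} contraction (Definition \ref{def:contr}), which is. So a Morse element that is not weakly contracting excludes all of these geometries at once. Such elements exist in infinitely presented small cancellation groups \cite{ACGH}. We find one in an automatic group.

For an element $f$ of a finitely generated group, let $\mathrm{div}_f(r)$ be the length of a shortest path in the Cayley graph from $f^{-r}$ to $f^r$ that avoids the open ball of radius $r$ about the identity.

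\begin{introthm}\label{thm:A}
Let
$$G=\langle x,y,s,t \mid xy=yx,\ \ xs=sy,\ \ t(xy)=(xy)t,\ \ t(sxs)=(sxs)t\rangle$$
and let $f=tsts^{-1}$. Then:
\begin{enumerate}
\item $G$ is automatic;
\item $f$ is a Morse element, but $\langle f\rangle$ is not weakly contracting;
\item $\mathrm{div}_f(r)$ lies between two positive multiples of $r^{3/2}$.
\end{enumerate}
\end{introthm}

Item (3) should be compared with the CAT(0) setting, where periodic geodesics diverge either linearly or at least quadratically \cite{KL}. That gap is therefore not a consequence of automaticity. On the other hand, two-sided control on the paths is enough for contraction.

\begin{introthm}\label{thm:B}
In a biautomatic group, every bi-infinite Morse quasi-geodesic is weakly contracting.
\end{introthm}

Our proof follows the plan of \cite[Section 3]{SZ}. There, tripods give one geodesic passing near the projection of a point, convexity of balls extends this to all geodesics, and contraction follows. Here the tripods and the convexity are replaced by fellow-travelling at the two ends of a path. Theorem \ref{thm:B} overlaps with the results of \cite{DSZ26} on quasi-consistent bicombings, which are obtained through navigable path systems. We give a short direct proof, and the main new result is Theorem \ref{thm:A}.

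\subsection*{Consequences for the geometry of automatic groups}
Together, these results answer the question above in the negative.

\begin{introthm}{\rm (Theorems \ref{thm:A} and \ref{thm:B}, with \cite{SZ,HHP,DSZ26})}\label{thm:C}
The automatic group $G$ is not quasi-isometric to any of the following:
\begin{enumerate}
\item a biautomatic group;
\item an injective metric space or a hierarchically hyperbolic space;
\item a geodesic space with a bounded geodesic combing, such as a CAT(0) space.
\end{enumerate}
\end{introthm}

In particular, neither $G$ nor any group commensurable with it is biautomatic. Theorem \ref{thm:A} also shows that the result of \cite{DSZ26} on geodesic combings does not extend to quasi-geodesic combings, even if the combing comes from an automatic structure and one only asks for weak contraction.

Automatic groups do have the weak Morse local-to-global property \cite{DSZ25}. The full property of \cite{RST} is usually deduced from contraction, and Theorem \ref{thm:A} closes that route. We leave the following open.

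\begin{question}
Is every automatic group Morse local-to-global?
\end{question}

\subsection*{The construction}
The group $V=\langle x,y,s\mid xy=yx,\ xs=sy\rangle$ is that of Burns, Karrass and Solitar \cite{BKS}, and $G$ is obtained by adding a letter $t$ that centralises the free subgroup $C=\langle xy,sxs\rangle$. The cosets $C$ and $sC$ bound a strip made of flat triangles, each one unit larger than the previous one. At distance $r$ along the strip the width is about $\sqrt r$, and this is the source of the exponent $3/2$. The common sides of the triangles can be viewed as the trajectory of a head bouncing between the ends of a tape, as in the $S$-machines of \cite{SBR}.

To comb $G$, whenever we cross such a strip on the way back to the identity we also slide towards its thin end, by an amount comparable to the width. This resembles the memoryless algorithm for online optimisation in \cite{BGK}. The resulting maps between cosets of $C$ do not increase distances, which is a version of the limited crossover condition of Hermiller, Holt, Rees and Susse \cite{HHRS}. Their synchronous combination theorem relies on geodesic coset representatives. We instead arrange that the time needed to cross a strip changes only along edges that get collapsed, so that the delays between neighbouring paths telescope.

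\subsection*{Outline}
Section \ref{sec:prelim} collects definitions, and Section \ref{sec:biaut} contains the proof of Theorem \ref{thm:B}. In Section \ref{sec:cosets} we construct normal forms for the cosets of $C$ in $V$. Section \ref{sec:f} proves items (2) and (3) of Theorem \ref{thm:A}, as well as Theorem \ref{thm:C}. Item (1) is proved in Section \ref{sec:auto}.

\section{Preliminaries}\label{sec:prelim}

A path in a graph is a finite sequence of vertices in which consecutive terms are equal or adjacent. We write $\alpha^-$ and $\alpha^+$ for the initial and terminal vertices of a path $\alpha$. For $n\in\Z$ we set $n_+=\max\{n,0\}$ and $n_-=\max\{-n,0\}$.

\begin{definition}(Morse)
A subset $Y$ of a geodesic space is \emph{Morse} if for all $\lambda,\epsilon$ there is a neighbourhood of $Y$ of finite radius containing all $(\lambda,\epsilon)$-quasi-geodesics with endpoints in $Y$. An element $f$ of a finitely generated group is \emph{Morse} if $n\mapsto f^n$ is a quasi-geodesic with Morse image.
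\end{definition}

\begin{definition}(Contraction)\label{def:contr}
A subset $Y$ of a metric space $X$ is \emph{strongly contracting} if balls disjoint from $Y$ have coarse closest point projections to $Y$ of uniformly bounded diameter. It is \emph{weakly contracting} if there are $\kappa\geq 1$ and a map $\pi\colon X\to Y$ such that, for all $v,v'\in X$,
\begin{enumerate}
\item $d(v,\pi(v))\leq \kappa\, d(v,Y)+\kappa$, and
\item if $d(v,v')\leq d(v,Y)/\kappa-\kappa$ then $d(\pi(v),\pi(v'))\leq\kappa$.
\end{enumerate}
\end{definition}

Strongly contracting sets are weakly contracting, with $\pi$ a coarse closest point projection. Being Morse and being weakly contracting are both preserved by quasi-isometries and by passing to a set at finite Hausdorff distance; for the latter property one composes $\pi$ with the quasi-isometry and a quasi-inverse. In a locally finite graph, a bi-infinite Morse quasi-geodesic lies at finite Hausdorff distance from a bi-infinite geodesic, by the Arzel\`a--Ascoli theorem.

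We will use the Morse property in the form of \emph{middle recurrence}, introduced in \cite{DMS}.

\begin{proposition}[{\cite[Theorem 1.2]{ADT}}]\label{prop:recurrence}
Let $Y\colon\Z\to X$ be a Morse geodesic in a connected graph. For every $\lambda$ there is $R$ such that, if $b-a\geq 3$, every path from $Y(a)$ to $Y(b)$ of length at most $\lambda(b-a)$ passes within $R$ of $Y(m)$ for some integer $m$ in the middle third of $[a,b]$.
\end{proposition}

Let $H$ be a group and let $\mathcal A$ be a finite alphabet, closed under inverses, whose letters represent generators of $H$. Letters may represent the identity. A word $w$ represents an element $\overline w$. We write $w(i)$ for the element represented by its prefix of length $i$, with $w(i)=\overline w$ for $i\geq |w|$. Two paths, starting at $h,h'$ and labelled by $w,w'$, \emph{$K$-fellow travel} if $d(hw(i),h'w'(i))\leq K$ for all $i\geq0$.

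\begin{definition}(Automatic structures, \cite[Theorem 2.3.5 and Definition 2.5.4]{ECH})
A regular language $L\subseteq\mathcal A^*$ mapping onto $H$ is an \emph{automatic structure} if there is $K$ such that any two paths labelled by words of $L$, starting at $1$ and ending at distance at most $1$ from each other, $K$-fellow travel. It is a \emph{biautomatic structure} if the language of formal inverses of words of $L$ is an automatic structure as well.
\end{definition}

Only the following consequence of biautomaticity will be needed.

\begin{definition}(Consistent path systems)
A set $\cP$ of oriented paths in a connected graph is a \emph{consistent path system} with constant $K\in\Z_{\geq1}$ if:
\begin{enumerate}
\item[(P1)] every ordered pair of vertices is joined by a path in $\cP$, and subpaths of paths in $\cP$ are in $\cP$;
\item[(P2)] every $\alpha\in\cP$ has length at most $Kd(\alpha^-,\alpha^+)+K$;
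\item[(P3)] if $\alpha,\beta\in\cP$ satisfy $d(\alpha^-,\beta^-)\leq r$ and $d(\alpha^+,\beta^+)\leq r$, then their Hausdorff distance is at most $K(r+1)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:system}
Every biautomatic group has a locally finite Cayley graph with a consistent path system.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.5.1]{ECH} we can take a biautomatic structure $L$ with unique representatives. By \cite[Lemma 2.3.9]{ECH}, the length of $w\in L$ is then bounded by a linear function of $d(1,\overline w)$. Moving the endpoints one step at a time shows that paths labelled by words of $L$ satisfy (P3) for some $K$. Let $\cP$ consist of all paths labelled by subwords of words of $L$, so that (P1) holds. Since $L$ is regular, each such subword can be completed to a word of $L$ by a prefix and a suffix of uniformly bounded length. Hence (P2) and (P3) hold for $\cP$.
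\end{proof}

\section{Morse lines are weakly contracting in biautomatic groups}\label{sec:biaut}

Throughout this section $X$ is a connected graph with a consistent path system $\cP$ with constant $K$, and $Y\colon\Z\to X$ is a Morse geodesic. Let $R\geq1$ be an integer given by Proposition \ref{prop:recurrence} for $\lambda=20K^2$. For $\alpha\in\cP$, let $I(\alpha)$ be the smallest interval of integers containing every $i$ with $d(Y(i),\alpha)\leq R$. We say that $\alpha$ \emph{visits} $Y$ if $I(\alpha)\neq\emptyset$.

We first record that a path which is moderately close to two distant points of $Y$ is very close to $Y$ in between.

\begin{lemma}\label{lem:return}
Let $r\geq R$, and let $v,v'$ be vertices of $\alpha\in\cP$ within $r$ of $Y(a),Y(b)$ respectively, where $b-a>6r$. Then some vertex of $\alpha$ strictly between $v$ and $v'$ is within $R$ of a point $Y(m)$ with $a<m<b$.

Consequently, every $\alpha\in\cP$ passes within $7R$ of $Y(m)$ for all $m\in I(\alpha)$.
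\end{lemma}

\begin{proof}
Put $l=b-a$. Join $Y(a)$ to $v$ and $v'$ to $Y(b)$ by geodesics, and join $v$ to $v'$ along $\alpha$. This path has length at most $2r+K(l+2r)+K\leq 3Kl$, so it passes within $R$ of $Y(m)$ for some $m$ in the middle third of $[a,b]$. The two geodesics stay at distance at least $l/3-r>R$ from $Y(m)$, which proves the first statement. Taking $r=R$, we see that consecutive elements of $\{i: d(Y(i),\alpha)\leq R\}$ differ by at most $6R$, which gives the second.
\end{proof}

The next lemma takes the place of the tripods in \cite{SZ}.

\begin{lemma}\label{lem:overlap}
If $\alpha,\beta\in\cP$ visit $Y$ and $\alpha^-=\beta^-$, then $I(\alpha)$ and $I(\beta)$ are at distance at most $6R$.
\end{lemma}

\begin{proof}
Otherwise we may assume that $a=\max I(\alpha)$ and $b=\min I(\beta)$ satisfy $l=b-a>6R$. Pass to initial subpaths so that $\alpha^+$ and $\beta^+$ are within $R$ of $Y(a)$ and $Y(b)$. By (P3), $\alpha$ and $\beta$ are then at Hausdorff distance at most $K(l+2R+1)\leq 2Kl$.

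If $\alpha$ has a vertex at distance exactly $(2K+2)l$ from $\alpha^+$, call it $v$ and choose a vertex $v'$ of $\beta$ within $2Kl$ of $v$. If not, let $v=v'=\alpha^-$. Consider the path from $Y(a)$ to $Y(b)$ that follows a geodesic to $\alpha^+$, runs backwards along $\alpha$ to $v$, follows a geodesic to $v'$, runs along $\beta$ to $\beta^+$, and follows a geodesic to $Y(b)$. By (P2) its length is at most
$$2R+\big(K(2K+2)l+K\big)+2Kl+\big(K(4K+4)l+K\big)\leq 20K^2l.$$
Let $N$ be the $R$-neighbourhood of the middle third of $Y|_{[a,b]}$. The paths $\alpha$ and $\beta$ avoid $N$ by the choice of $a$ and $b$. The first and last geodesics avoid $N$ because $l>6R$. If $v\neq v'$, the geodesic between them stays at distance at least $2l$ from $\alpha^+$, while $N$ lies within $l$ of $\alpha^+$. So the whole path avoids $N$, contradicting the choice of $R$.
\end{proof}

We can now define two projections, one for each end of a path.

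\begin{lemma}\label{lem:proj}
There are integer-valued functions $\pi^-,\pi^+$ on the vertices of $X$ such that every $\alpha\in\cP$ that visits $Y$ passes within $10R$ of both $Y(\pi^-(\alpha^-))$ and $Y(\pi^+(\alpha^+))$.
\end{lemma}

\begin{proof}
Fix a vertex $v$, and consider the $3R$-neighbourhoods of the intervals $I(\alpha)$, where $\alpha$ ranges over the paths of $\cP$ that start at $v$ and visit $Y$. These are finite intervals which pairwise intersect by Lemma \ref{lem:overlap}, so they have a common point $\pi^-(v)$. Lemma \ref{lem:return} gives the required bound. To define $\pi^+$, apply the same argument to the reversed paths, which also form a consistent path system.
\end{proof}

It remains to show that a path with distant projections has to visit $Y$.

\begin{lemma}\label{lem:visit}
Let $D=6(10R+2K)+60R$. If $|\pi^-(v)-\pi^+(v')|>D$, then every path of $\cP$ from $v$ to $v'$ visits $Y$.
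\end{lemma}

\begin{proof}
Take a path of $\cP$ from a point of $Y$ to $v'$. Let $\beta=(v_0,\dots,v_k)$, with $v_k=v'$, be its terminal subpath starting at the last vertex within $R$ of $Y$. Each initial subpath of $\beta$ visits $Y$, so $\beta$ passes within $10R$ of $Y(\pi^+(v_j))$ for every $j$. Only the first vertex of $\beta$ is within $R$ of $Y$, so Lemma \ref{lem:return} gives $|\pi^+(v_j)-\pi^+(v')|\leq 60R$. Therefore
$$|\pi^-(v)-\pi^+(v_j)|>6(10R+2K)\quad\text{for all } j.$$

We show by induction on $j$ that all paths of $\cP$ from $v$ to $v_j$ visit $Y$. This is clear for $j=0$. If it holds for $j$, then such a path passes within $10R$ of $Y(\pi^-(v))$ and $Y(\pi^+(v_j))$. By (P3), any path of $\cP$ from $v$ to $v_{j+1}$ passes within $10R+2K$ of these two points, and so it visits $Y$ by Lemma \ref{lem:return}.
\end{proof}

In view of Lemma \ref{lem:system}, the following implies Theorem \ref{thm:B}.

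\begin{theorem}\label{thm:contracting}
The geodesic $Y$ is weakly contracting.
\end{theorem}

\begin{proof}
Set $\pi(v)=Y(\pi^-(v))$. Lemma \ref{lem:proj}, applied to a path from $v$ to a closest point of $Y$, gives $d(v,\pi(v))\leq Kd(v,Y)+K+10R$. Now suppose that $Kd(v,v')+K<d(v,Y)-R$. By (P2), a path of $\cP$ from $v$ to $v'$ does not visit $Y$, and hence neither does the trivial path at $v'$. By Lemma \ref{lem:visit}, both $\pi^-(v)$ and $\pi^-(v')$ are within $D$ of $\pi^+(v')$. Thus $d(\pi(v),\pi(v'))\leq 2D$.
\end{proof}

\section{Normal forms for the cosets of $C$}\label{sec:cosets}

For the rest of the paper we set
$$V=\langle x,y,s\mid xy=yx,\ xs=sy\rangle,\quad A=\langle x,y\rangle\cong\Z^2,\quad u=xy,\quad e=sxs=s^2y,\quad C=\langle u,e\rangle.$$
Thus $G$ is the HNN extension of $V$ whose stable letter $t$ centralises $C$. The word metrics on $V$ and $G$ are taken with respect to $\{x,y,s\}$ and $\{x,y,s,t\}$. Killing $t$ retracts $G$ onto $V$, so $V$ is isometrically embedded.

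\subsection{Flats and coordinates}
The group $V$ is an HNN extension of $A$. We call the vertices $gA$ of its Bass--Serre tree $T$ \emph{flats}. The neighbours of $A$ are the flats $y^ksA$ and $x^ks^{-1}A$ for $k\in\Z$, and these are all distinct. Let $T_C$ be the union of the $C$-translates of the path $A,sA,eA$.

\begin{lemma}\label{lem:hull}
The group $C$ is free on $u,e$, and $T_C$ is a subtree of $T$. All neighbours of $A$ lie in $T_C$, and $C\cap A=\langle u\rangle$. The flat $sA$ has exactly two neighbours in $T_C$, namely $A$ and $eA$, and it has trivial stabiliser in $C$.
\end{lemma}

\begin{proof}
Let $F$ be the free group on $u,e$. Let $S$ be the subdivided Bass--Serre tree of $F$ as an HNN extension of $\langle u\rangle$ over the trivial group. Its vertex set is $F/\langle u\rangle\sqcup F$, and $h\in F$ is joined to $h\langle u\rangle$ and $he\langle u\rangle$. Map $S$ equivariantly onto $T_C$ by $h\langle u\rangle\mapsto hA$ and $h\mapsto hsA$. The two neighbours of $1$ go to the distinct flats $A$ and $eA$. The neighbours $u^k$ and $u^ke^{-1}$ of $\langle u\rangle$ go to $y^ksA$ and $x^ks^{-1}A$, so they are mapped bijectively onto the neighbours of $A$. A locally injective map of trees is injective, and all the statements follow.
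\end{proof}

We call the flats $cA$ with $c\in C$ \emph{inner}, and the flats not in $T_C$ \emph{outer}. Let $B\subseteq V$ be the union of the flats whose closest vertex in $T_C$ is $sA$. By Lemma \ref{lem:hull}, $V$ is the disjoint union of $CA$ and the sets $cB$ for $c\in C$, and each element of $CA$ is uniquely of the form $cx^n$.

We give each flat in $B$ an \emph{origin} $o$, and we call $(I,J)$ the \emph{coordinates} of $ox^Iy^J$. The origin of $sA$ is $z=su^{-1}$. We also set $z'=e^{-1}z$ and
$$[I,J]=zx^Iy^J=sx^{I-1}y^{J-1}.$$
The relations $x^ns=sy^n$ and $y^ns^{-1}=s^{-1}x^n$ give
\begin{equation}\label{eq:basic}
[0,J]=x^Jz,\qquad [I,0]=ey^Iz',\qquad x^ns=[1,n+1],\qquad ey^ns^{-1}=[n+2,1].
\end{equation}
They also give $sx^ie=ey^{i-1}xs=eu^{i-1}sy^{2-i}$, that is,
\begin{equation}\label{eq:machine}
[I,1]\,e=eu^{I-2}\,[1,4-I].
\end{equation}

Suppose that a flat $P$ in $B$ has origin $o$, and that $Q$ is a neighbour of $P$ further from $T_C$. Then $Q$ contains a unique element of the form $oy^ns$ or $ox^ns^{-1}$, which we take as its origin. (For $P=sA$ the value $n=1$ does not occur.) It is convenient to rename the coordinates of $Q$:
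$$(p,q)=(J,I)\ \text{ and }\ a=x\quad\text{if the origin is } oy^ns,$$
$$(p,q)=(I,J)\ \text{ and }\ a=y\quad\text{if the origin is } ox^ns^{-1}.$$
Right multiplication by $a$ increases $q$ by one. The $s$-edges between $Q$ and $P$ are those at the points with $q=0$. They join $(p,0)$ to $ox^py^n$ in the first case, and to $ox^ny^p$ in the second.

\subsection{The normal forms}
We assign a \emph{last letter} $b$ to each $g\in V\setminus C$, in a way that is invariant under left multiplication by $C$, and we call $gb^{-1}$ the \emph{parent} of $g$.
\begin{center}
\begin{tabular}{l|l|l}
$g$ & condition & last letter\\ \hline
$x^n$ & $n>0$ & $y^{-1}$\\
 & $n<0$ & $x^{-1}$\\ \hline
$[I,J]$ & $J<0$ & $y^{-1}$\\
 & $I<0\leq J$ & $x^{-1}$\\
 & $I,J>0$ & $u$\\
 & $I=0\leq J$ & $z$\\
 & $J=0<I$ & $z'$\\ \hline
$(p,q)$ in an outer flat $Q$ & $p,q>0$ & $u$\\
 & $p\leq 0<q$ & $a$\\
 & $q<0$ & $a^{-1}$\\
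 & $q=0$ & the letter $s^{\pm1}$ that ends the origin of $Q$
\end{tabular}
\end{center}
Repeatedly passing to parents produces the \emph{ancestors} of $g$, among which we count $g$ itself, and it ends at an element $c(g)\in C$. Let $w(g)$ be the word of last letters read from $c(g)$ to $g$, with each $u$ spelled as $xy$, and let $\tau(g)=|w(g)|$. Then $g=c(g)\overline{w(g)}$. The map $c$ is $C$-equivariant, while $w$ and $\tau$ are $C$-invariant.

Explicitly, $c(x^n)=u^{n_+}$, and $w(x^n)$ is $y^{-n}$ for $n\geq0$ and $x^n$ for $n<0$. For $g=[I,J]$, put $\mu(g)=\mu=J_+-I_+$ and $r=\min\{I_+,J_+\}$. By \eqref{eq:basic},
\begin{equation}\label{eq:root}
\begin{aligned}
c(g)&=u^{\mu}, & w(g)&=y^{-\mu}\,z\,(xy)^r\,x^{-I_-}y^{-J_-} &&\text{if }\mu\geq0,\\
c(g)&=eu^{-\mu}, & w(g)&=x^{\mu}\,z'\,(xy)^r\,x^{-I_-}y^{-J_-} &&\text{if }\mu<0.
\end{aligned}
\end{equation}
Hence $\tau(x^n)=|n|$ and $\tau([I,J])=|I|+|J|+1$. In an outer flIn an outer flat, the point $(p,q)$ has exactly one ancestor with second coordinate $q'$ for each $q'$ between $0$ and $q$, namely
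\begin{equation}\label{eq:outer}
\big(p-\min\{p_+,(q-q')_+\},\ q'\big).
\end{equation}
We extend $\mu$ to $B$ by giving each point of an outer flat the value of its parent. The formula for $c(g)$ in \eqref{eq:root} then holds on all of $B$.

The parents were chosen to make the last item of the following lemma true.

\begin{lemma}\label{lem:mu}
Let $g,g'\in B$.
\begin{enumerate}
\item If $g'=gs$ then $\mu(g')=\mu(g)$.
\item If $g'\in\{gx,gy,gu\}$ then $|\mu(g')-\mu(g)|\leq1$.
\item If exactly one coordinate of $g$ is negative then $\tau(gu)=\tau(g)$. Otherwise $\mu(gu)=\mu(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), one of the two points lies in an outer flat and has the other as its parent. For (2) and (3), we claim that on each flat $P$ in $B$ we have
$$\mu=\varphi_P(J_+-I_+)\qquad\text{and}\qquad \tau=\tau_P+|I|+|J|,$$
where $\varphi_P\colon\Z\to\Z$ is $1$-Lipschitz and $\tau_P$ is a constant. This holds for $P=sA$. Suppose that it holds for $P$, and let $Q$ and $n$ be as in the definition of origins. By \eqref{eq:outer}, the ancestors of $(p,q)\in Q$ leave $Q$ at a point $(p',0)$ with $p'_+=(p_+-q_+)_+$. So $\mu(p,q)=\varphi_P(\pm(p'_+-n_+))$, with the sign depending only on $Q$, and this is a $1$-Lipschitz function of $p_+-q_+$. Moreover $\tau(p',0)=\tau_P+|n|+1+|p'|$, and passing to the parent within $Q$ decreases $\tau$ and $|p|+|q|$ by the same amount. This proves the claim.

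Multiplication by $x$, $y$ or $u$ changes $J_+-I_+$ by at most one. Multiplication by $u$ preserves $|I|+|J|$ if exactly one of $I,J$ is negative, and it preserves $J_+-I_+$ otherwise.
\end{proof}

The next two lemmas say that $L_0=w(V)$, which contains exactly one word for each coset $Cg$, is a strong synchronous automatic coset system in the terminology of \cite{HHRS}.

\begin{lemma}\label{lem:regular}
The language $L_0$ is regular.
\end{lemma}

\begin{proof}
It suffices to prove this with $u$ treated as one letter. From the table and \eqref{eq:basic}, the children of $g$, that is, the elements with parent $g$, are as follows.
\begin{itemize}
\item If $g\in Cx^n$: for $n\geq0$, the elements $gy^{-1}\in Cx^{n+1}$ and $gz\in C[0,n]$; for $n\leq 0$, the element $gx^{-1}\in Cx^{n-1}$; for $n<0$, the element $gz'\in C[-n,0]$.
\item If $g=[I,J]$: the element $[I,J-1]$ if $J\leq0$; the element $[I-1,J]$ if $I\leq0\leq J$; the element $[I+1,J+1]$ if $I,J\geq0$; the element $gs$ if $J\neq1$; the element $gs^{-1}$ if $I\neq1$.
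\item If $g=(p,q)$ in an outer flat: the point $(p+1,q+1)$ if $p,q\geq0$; the point $(p,q+1)$ if $p\leq0\leq q$; the point $(p,q-1)$ if $q\leq0$; and both of $gs^{\pm1}$, except for the parent of $g$ when $q=0$.
\end{itemize}
If $g$ has coordinates $(I,J)$, then a child $gs$ has $(p,q)=(I,0)$ and a child $gs^{-1}$ has $(p,q)=(J,0)$.

Define the state of $g$ to consist of the kind of its flat (inner, a translate of $sA$ by $C$, or one of the two kinds of outer flat) together with $n$, respectively the two coordinates, truncated to the interval $[-2,2]$. Within a flat, passing to a child never decreases the absolute value of any of these numbers. So the state of $g$ determines the last letters and the states of its children. This gives a finite automaton accepting $L_0$.
\end{proof}

\begin{lemma}\label{lem:fellow}
The function $\tau$ is Lipschitz on $V$. There is $K$ such that, for adjacent $g,g'\in V$, the paths from $c(g)$ and $c(g')$ labelled by $w(g)$ and $w(g')$ $K$-fellow travel.
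\end{lemma}

\begin{proof}
The formulas for $\tau$ show that it changes by one along edges inside a flat and along $s$-edges that meet an outer flat. Up to the action of $C$, the remaining edges join $x^n$ to $[1,n+1]$ or $ey^n$ to $[n+2,1]$, and $\tau$ changes by at most $4$ along these.

Next we bound the Hausdorff distance between the sets of ancestors of $g$ and $g'$, working up to the action of $C$.

\emph{Edges in an inner flat.} Either one point is the parent of the other, or the two sets run along adjacent parallel segments whose lengths differ by one.

\emph{Edges in $sA$.} Each exponent in \eqref{eq:root} changes by at most one. If $\mu(g)$ and $\mu(g')$ fall under the same line of \eqref{eq:root}, then the two paths consist of boundedly many straight segments, and corresponding segments are parallel in a common flat with uniformly close endpoints. Otherwise the two values of $\mu$ are $0$ and $-1$. Then the parts in $sA$ are close for the same reason, and the remaining parts are uniformly close to $z$.

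\emph{Edges in an outer flat.} By \eqref{eq:outer}, the ancestors in that flat form sets at Hausdorff distance at most $1$, and they leave the flat at equal or adjacent points. The parents of these points are equal or adjacent in the next flat. Repeating this, we reach the previous case.

\emph{$s$-edges meeting an outer flat.} One point is the parent of the other.

\emph{The edge from $x^n$ to $[1,n+1]$.} If $n\geq0$, the ancestors of $[1,n+1]$ continue with $[0,n]$ and $x^n$. If $n<0$, they are the points $x^js$ for $n\leq j\leq -1$ together with $ey$ and $eu$, while those of $x^n$ are the $x^j$ for $n\leq j\leq0$.

\emph{The edge from $ey^n$ to $[n+2,1]$.} If $n\geq0$, the ancestors of $[n+2,1]$ continue with $[n+1,0]$ and $ey^{n+1}$, and we are reduced to the first case. If $n\leq-2$, they are the points $ey^js^{-1}$ for $n\leq j\leq-2$ together with $x$ and $u$, while those of $ey^n$ are the $ey^j$ for $n\leq j\leq0$. The value $n=-1$ gives a single edge.

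Finally, each path passes through an ancestor $v$ exactly at time $\tau(v)$, and it does so at least every two steps. Since $\tau$ is Lipschitz, the two paths pass through nearby ancestors at nearby times. Hence they fellow travel.
\end{proof}

We say that a $C$-invariant function $h$ on $V$ is \emph{regular} if it takes finitely many values and $w(h^{-1}(j))$ is a regular language for each value $j$. A $C$-invariant subset is \emph{regular} if its indicator function is. Any function of finitely many regular functions is regular.

\begin{lemma}\label{lem:local}
Fix $v\in V$. The functions $g\mapsto c(g)^{-1}c(gv)$ and $g\mapsto\tau(gv)-\tau(g)$ are regular. If $h$ is regular then so is $g\mapsto h(gv)$.
\end{lemma}

\begin{proof}
The first two functions take finitely many values by Lemma \ref{lem:fellow}. For $c\in C$, the pairs $(w(g),w(gv))$ with $c(g)^{-1}c(gv)=c$ are exactly the pairs $(w,w')\in L_0\times L_0$ with $\overline wv=c\overline{w'}$. For such pairs the differences $w(i)^{-1}cw'(i)$ lie in a fixed finite set, again by Lemma \ref{lem:fellow}. So these pairs are recognised by a finite automaton that reads the two words synchronously and stores the current difference. The automaton can also record $|w'|-|w|$ and the value of $h$ on $\overline{w'}$. Projecting to the first word preserves regularity, and the lemma follows.
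\end{proof}

\section{The element $f$ is Morse but not contracting}\label{sec:f}

Define $c_n,c_n'\in C$ for all $n\in\Z$ by
$$c_0=c_0'=1,\qquad c_{n+1}=c_n\,eu^{-2n-1},\qquad c'_{n+1}=c'_n\,eu^{-2n-2}.$$
The identity preceding \eqref{eq:machine} can be written as $sx^i\cdot eu^{i-2}=eu^{i-1}\cdot sx^{i-2}$. By induction in both directions, it gives $sc_n'=c_nsx^{-2n}$. Since $t$ centralises $C$, we obtain
\begin{equation}\label{eq:conj}
s^{-1}c_ns=c'_nx^{2n}\qquad\text{and}\qquad c_n^{-1}fc_n=t\,sx^{-2n}\,t\,x^{2n}s^{-1}.
\end{equation}
Clearly $d(1,c_n)=O(n^2)$. For a lower bound we use the $1$-Lipschitz homomorphism $\eta\colon G\to\Z$ with $\eta(x)=\eta(y)=1$ and $\eta(s)=\eta(t)=0$. It satisfies
\begin{equation}\label{eq:height}
\eta(f)=0\qquad\text{and}\qquad\eta(c_n)=n-2n^2\quad\text{for } n\geq0.
\end{equation}
Thus $c_n$ is at distance about $n^2$ from the identity, but within $O(n)$ of $sC$. The following lemma says that $C$ and $sC$ are nowhere closer than this.

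\begin{lemma}\label{lem:width}
There is $\kappa$ such that $d(1,c)\leq\kappa\, d(c,sC)^2$ for all $c\in C$. In particular $C\cap sCs^{-1}$ is trivial.
\end{lemma}

\begin{proof}
The exponent sum of $s$ is constant on each flat, so flats have a parity. By Lemma \ref{lem:hull}, the even vertices of $T_C$ have all their neighbours in $T_C$ and the odd ones have exactly two. For $sT_C$ the parities are exchanged. So $\Lambda=T_C\cap sT_C$, which contains $sA$, is a line. The distinct flats $c_nsA=sc'_nA$ lie on $\Lambda$, and $c_nsA$ and $c_{n+1}sA$ are both adjacent to $c_{n+1}A$. Hence the vertices of $\Lambda$ are exactly the flats $c_nA$ and $c_nsA$.

Let $D=d(c,sC)\geq1$. A geodesic from $c$ to $sC$ gives a path in $T$ from $T_C$ to $sT_C$, so it contains a point $g$ in a flat of $\Lambda$. Since $\tau$ is Lipschitz and vanishes on $C$, both $\tau(g)$ and $\tau(s^{-1}g)$ are $O(D)$. We compute them using \eqref{eq:basic} and \eqref{eq:conj}.
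\begin{itemize}
\item If $g=c_n[I,J]$, then $s^{-1}g=c_n'x^{2n+I-1}y^{J-1}$. So $\tau(g)=|I|+|J|+1$ and $\tau(s^{-1}g)=|2n+I-J|$.
\item If $g=c_nx^Iy^J$, then $s^{-1}g=c'_nx^{2n}s^{-1}x^Iy^J\in C[I+2-2n,J+1]$. So $\tau(g)=|I-J|$ and $\tau(s^{-1}g)=|I+2-2n|+|J+1|+1$.
\end{itemize}
In both cases $I$, $J$ and $n$ are $O(D)$. Hence $d(1,g)=O(D^2)$, and the same holds for $d(1,c)$.

Elements of $C\cap sCs^{-1}$ are at distance $1$ from $sC$. So this subgroup of the free group $C$ is finite, and therefore trivial.
\end{proof}

We can now prove items (2) and (3) of Theorem \ref{thm:A}.

\begin{proposition}\label{prop:f}
The element $f$ is Morse, $\langle f\rangle$ is not weakly contracting, and $\mathrm{div}_f(r)$ lies between two positive multiples of $r^{3/2}$.
\end{proposition}

\begin{proof}
The exponent sum of $t$ shows that every element of $f^kV$ is at distance at least $2|k|$ from the identity.

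\emph{Morse.} In the Bass--Serre tree of $G$, the edge $gC$ joins the vertices $gV$ and $gtV$. The element $f$ is loxodromic, and the edges of its axis are $f^kC$ and $f^ktsC$ for $k\in\Z$. The edges $C$ and $tsC$ have common stabiliser $t(C\cap sCs^{-1})t^{-1}=1$. A loxodromic element of a tree action is WPD if some segment of its axis has finite pointwise stabiliser \cite[Corollary 4.3]{MO}. Loxodromic WPD elements of finitely generated groups are Morse, by \cite[Theorem 6.8]{DGO} and \cite[Theorem 1]{Sis}. So $f$ is Morse.

\emph{Not weakly contracting.} Suppose that $\pi$ and $\kappa$ are as in Definition \ref{def:contr}. Fix an integer $m>\kappa$, and then $n>0$ so large that $m(4n+4)\leq(2n^2-n)/\kappa-\kappa$. Let $v_k=f^kc_n$. By \eqref{eq:conj} and \eqref{eq:height} we have $d(v_k,v_{k+m})\leq m(4n+4)$ and $d(v_k,\langle f\rangle)\geq2n^2-n$. Hence $d(\pi(v_0),\pi(v_{jm}))\leq j\kappa$ for all $j\geq0$. However, $d(\pi(v_k),f^k)$ is bounded independently of $k$, and $d(1,f^{jm})\geq2jm$. This is a contradiction for large $j$.

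\emph{Upper bound.} Let $n$ be the least positive integer with $2n^2-n\geq r$. Go from $f^{-r}$ to $f^{-r}c_n$ along a geodesic inside $f^{-r}V$. Then read $2r$ copies of the word for $c_n^{-1}fc_n$ in \eqref{eq:conj}, arriving at $f^rc_n$; along this part $\eta\leq-r$. Finally go to $f^r$ along a geodesic inside $f^rV$. This path avoids the open ball of radius $r$, and its length is $O(n^2+rn)=O(r^{3/2})$.

\emph{Lower bound.} A path from $f^{-r}$ to $f^r$ projects to a path in the Bass--Serre tree, which crosses the edges of the axis between $f^{-r}V$ and $f^rV$ for the first time in their natural order. Fix $k$ with $|k|\leq r/8$. The first crossing of $f^kC$ goes from $f^kc$ to $f^kct$, and the first crossing of $f^ktsC$ starts at $f^ktsc'$, for some $c,c'\in C$. The subpath between these crossings has length at least $d(ct,tsc')=d(c,sc')$. If the path avoids the open ball of radius $r$, then $d(1,c)\geq r-4|k|\geq r/2$. So this subpath has length at least $\sqrt{r/(2\kappa)}$, with $\kappa$ as in Lemma \ref{lem:width}. These subpaths do not overlap, and summing over $k$ gives the bound.
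\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Proposition \ref{prop:f}, every geodesic space quasi-isometric to $G$ contains a bi-infinite Morse quasi-geodesic that is not weakly contracting, and hence not strongly contracting. Theorem \ref{thm:B} excludes biautomatic groups. Injective spaces are excluded because their Morse subsets are strongly contracting \cite[Theorem 3.4]{SZ}, and every hierarchically hyperbolic space is quasi-isometric to an injective space \cite{HHP}. Spaces with a bounded geodesic combing are excluded because their Morse quasi-geodesics are strongly contracting \cite[Section 1.4]{DSZ26}. That $G$ is automatic is Theorem \ref{thm:automatic} below.
\end{proof}

\section{The group $G$ is automatic}\label{sec:auto}

\subsection{A retraction that keeps time}
Let $\Omega$ be the graph with vertex set $V\times\{0,1\}$ in which, writing $g=(g,0)$ and $g^*=(g,1)$, the edges are
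$$\{g,gu\},\qquad\{g,g^*\},\qquad\{g^*,ge\}\qquad(g\in V).$$
The group $V$ acts on $\Omega$ on the left. The component $W$ with vertex set $C\times\{0,1\}$ is the Cayley tree of $C$ with its $e$-edges subdivided, and the other components are its translates.

We now perturb $c$ and $\tau$ by bounded amounts, so that the first becomes $1$-Lipschitz and the second changes only along collapsed edges. No additive errors can be allowed here, since they would accumulate along paths in $G$.

\begin{proposition}\label{prop:retraction}
There are a $C$-equivariant map $\rho$ from the vertices of $\Omega$ to those of $W$, and a $C$-invariant integer-valued function $\ell$ with $\ell(g^*)=\ell(g)$, such that:
\begin{enumerate}
\item $\rho$ is the identity on $W$;
\item if $\omega,\omega'$ are adjacent, then either $\rho(\omega)=\rho(\omega')$, or these two vertices are adjacent and $\ell(\omega)=\ell(\omega')$;
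\item $c(g)^{-1}\rho(g)$, $c(g)^{-1}\rho(g^*)$ and $\ell(g)-\tau(g)$ are regular functions of $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma\colon\Z\to W$ be the geodesic line given by
$$\gamma(0)=1^*,\qquad\gamma(k)=u^{k-1},\qquad\gamma(-k)=eu^{k-1}\qquad(k\geq1).$$
On $V$ we start with $\ell=\tau$, with $\rho=c$ on $CA$, and with $\rho=\gamma\circ\mu$ on $B$, extended equivariantly. We then make three corrections, also extended by the action of $C$:
\begin{enumerate}
\item[(E1)] $\ell=\tau-4$ at $[1,J]$ for $J\geq4$ and at $[I,1]$ for $I\geq4$;
\item[(E2)] $\ell(x^ne^{\pm1}u^k)=|n|$ for $n\neq0$ and $|k|\leq2$;
\item[(E3)] $\rho(x^ne)=e$ for $n<0$.
\end{enumerate}
To locate the points in (E2) and (E3), note that
\begin{equation}\label{eq:parallel}
x^ne=[2,n+1]\,s,\qquad x^ne^{-1}=u^ne^{-1}\,[1-n,1]\,s^{-1}.
\end{equation}
For $n\neq0$, the first is the point $(p,q)=(2,0)$ of the outer flat with origin $zy^{n+1}s$. The second is a $C$-translate of the point $(1,0)$ of the outer flat with origin $zx^{1-n}s^{-1}$. So the points in (E1) and (E2) lie in distinct $C$-orbits, and the corrections are well defined. For $n<0$ and $h=x^ne$, the points $hu^{-1}=(1,-1)$ and $hu=(3,1)$ have $\mu=-1$ and $\mu=-2$, and $\mu(h)=-2$. Hence
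\begin{equation}\label{eq:E3}
\rho(hu^{-1})=e,\qquad\rho(h)=e,\qquad\rho(hu)=eu.
\end{equation}

\smallskip
\emph{Step 1: property (2) holds for the edges $\{g,gu\}$.}
In an inner flat, $\rho(x^nu)=u^{n_++1}$ is adjacent to $\rho(x^n)=u^{n_+}$, and $\ell=|n|$ at both points. In $B$, if neither endpoint was corrected, we use Lemma \ref{lem:mu}. If an endpoint appears in (E1), then both coordinates of $g$ are non-negative, so the edge is collapsed by $\rho$.

If an endpoint appears in (E2), then the edge lies on a line of points $(2+k,k)$ or $(1+k,k)$, $k\in\Z$. When both endpoints have $|k|\leq2$, they have the same value of $\ell$, and their images are equal or adjacent by Lemma \ref{lem:mu} and \eqref{eq:E3}. Otherwise $g$ corresponds to $k=2$ or $k=-3$. Then its coordinates are both non-negative or both negative, and the edge is collapsed.

\smallskip
\emph{Step 2: for all $g\in V$ we have $d_W(\rho(g),\rho(ge))\leq2$, and equality implies $\ell(g)=\ell(ge)$.}
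The flats $gA,gsA,geA$ form a path in $T$, and we distinguish three cases.

(a) None of the three flats is inner. Then we may assume that they all lie in $B$. As $e=sxs$, Lemma \ref{lem:mu} gives $|\mu(g)-\mu(ge)|\leq1$. So the distance is at most $1$, unless (E3) applies to $g$ or $ge$. It does not apply to $ge$, because $g\notin CA$. If $g=x^ne$ with $n<0$, then $gs$ and $gsx$ are the points $(0,0)$ and $(0,1)$ of an outer flat, so $\mu(ge)=\mu(g)=-2$. In this case $\rho(g)=e$ and $\rho(ge)=eu$ are again at distance $1$.

(b) The flat $gsA$ is inner. By \eqref{eq:basic} we may assume that $g=[I,1]$, so that $ge=eu^{I-2}[1,4-I]$ by \eqref{eq:machine}. Using $\mu([I,1])=1-I_+$, $\mu([1,4-I])=(4-I)_+-1$ and (E1), we find the following values.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
 & $\rho(g)$ & $\rho(ge)$ & distance & $\ell(g)$ & $\ell(ge)$\\ \hline
$I\leq0$ & $1$ & $e$ & $2$ & $2-I$ & $(6-I)-4$\\
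$I=1$ & $1^*$ & $e$ & $1$ & &\\
$I=2$ & $e$ & $e$ & $0$ & &\\
$I=3$ & $eu$ & $(eu)^*$ & $1$ & &\\
$I\geq4$ & $eu^{I-2}$ & $eu^{I-2}e$ & $2$ & $(I+2)-4$ & $I-2$
\end{tabular}
\end{center}

(c) One of $gA$ and $geA$ is inner. Then we may assume that the two points are $x^n$ and $x^ne^{\pm1}$. They have the same value of $\ell$, by (E2) if $n\neq0$ and trivially if $n=0$. So we only need to bound the distance by $2$, which is clear for $n=0$. For $n\neq0$ it follows from \eqref{eq:parallel} and (E3), which give
\begin{center}
\begin{tabular}{c|c|c|c}
 & $\rho(x^ne^{-1})$ & $\rho(x^n)$ & $\rho(x^ne)$\\ \hline
$n>0$ & $u^ne^{-1}\gamma(1)=u^ne^{-1}$ & $u^n=\gamma(n+1)$ & $\gamma(n-1)$\\
$n<0$ & $u^ne^{-1}\gamma(n)=u^{-1}$ & $1$ & $e$
\end{tabular}
\end{center}

\smallskip
\emph{Step 3: the vertices $g^*$.}
Set $\ell(g^*)=\ell(g)$. If $\rho(g)$ and $\rho(ge)$ are at distance $2$, let $\rho(g^*)$ be the vertex between them, and otherwise let $\rho(g^*)=\rho(ge)$. By Step 2, property (2) holds for the edges $\{g,g^*\}$ and $\{g^*,ge\}$. Property (1) is clear.

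\smallskip
\emph{Step 4: regularity.}
Before the corrections, $c(g)^{-1}\rho(g)$ is $1$ if $w(g)$ contains neither $z$ nor $z'$, it is $1^*$ if $w(g)$ begins with $z$, and it is $u^{-1}$ otherwise. So it is regular. For $N\geq1$, the sets $\bigcup_{n\geq N}Cx^n$ and $\bigcup_{n\leq-N}Cx^n$ are regular, since their words are powers of one letter. By \eqref{eq:basic}, each of (E1)--(E3) applies to a finite union of right translates of such sets, and these translates are regular by Lemma \ref{lem:local}. On each of them, the corrected value of $\ell-\tau$ is either $-4$ or of the form $\tau(gv)-\tau(g)$ for a fixed $v$, and (E3) sets $c(g)^{-1}\rho(g)=u^{-2}$. Hence $c(g)^{-1}\rho(g)$ and $\ell-\tau$ are regular. Finally, $c(g)^{-1}\rho(g^*)$ is determined by $c(g)^{-1}\rho(g)$, $c(g)^{-1}c(ge)$ and $c(ge)^{-1}\rho(ge)$, so it is regular by Lemma \ref{lem:local}.
\end{proof}

Since $\tau$ is Lipschitz and $\ell-\tau$ is bounded, $\ell$ changes by at most some constant $M$ along each edge of $\Omega$. If $\rho$ collapses $j$ edges of a geodesic from $\omega$ to $\omega'$, then it decreases the distance by at least $j$, while $\ell$ changes by at most $Mj$. Therefore, for $\omega,\omega'$ in the same component of $\Omega$,
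\begin{equation}\label{eq:telescope}
d_W(\rho\omega,\rho\omega')\leq d_\Omega(\omega,\omega'),\qquad
|\ell(\omega)-\ell(\omega')|\leq M\big(d_\Omega(\omega,\omega')-d_W(\rho\omega,\rho\omega')\big).
\end{equation}

\subsection{The automatic structure}
Let $N$ be a bound for $|\ell-\tau|$. For a vertex $\omega=(g,k)$ of $\Omega$, write $\rho(\omega)=(h,k')$ and define the word
$$m(\omega)=\lambda_{h^{-1}c(g)}\ w(g)\ \diamond^{\,N+\ell(g)-\tau(g)}.$$
Here $\diamond$ is a letter representing the identity, and $\lambda_c$ is a letter representing $c\in C$. By Proposition \ref{prop:retraction}(3), only finitely many letters $\lambda_c$ occur. The word $m(\omega)$ labels a path from $h$ to $g$, and it has length $\ell(\omega)+N+1$. Both $m(\omega)$ and $k'$ depend only on the $C$-orbit of $\omega$. Lemma \ref{lem:fellow} and Proposition \ref{prop:retraction}(3) give the following.
\begin{enumerate}
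\item[$(*)$] For every $D$ there is $D'$ such that, if the first coordinates of $\omega,\omega'$ are within $D$ in $V$, then $d_W(\rho\omega,\rho\omega')\leq D'$, $|\ell(\omega)-\ell(\omega')|\leq D'$, and the two paths just described $D'$-fellow travel.
\end{enumerate}
For $k',k\in\{0,1\}$, let $L_{k',k}$ be the set of words $m(\omega)$ where $\omega$ has second coordinate $k$ and $\rho(\omega)$ has second coordinate $k'$. It is regular by Proposition \ref{prop:retraction}(3). So is its sublanguage of words representing elements outside $C$, as these are the words with $w(g)$ non-empty.

Finally, we prove item (1) of Theorem \ref{thm:A}.

\begin{theorem}\label{thm:automatic}
The group $G$ is automatic.
\end{theorem}

\begin{proof}
Let $L$ be the set of words
\begin{equation}\label{eq:word}
w_C\ m_0\ t^{\varepsilon_1}\ m_1\cdots t^{\varepsilon_n}\ m_n\qquad(n\geq0,\ \varepsilon_i=\pm1)
\end{equation}
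such that:
\begin{itemize}
\item $w_C$ is a freely reduced word in the letters $u^{\pm1},e^{\pm1}$;
\item there are $k_0,\dots,k_{n+1}\in\{0,1\}$ with $k_{n+1}=0$ and $m_i\in L_{k_i,k_{i+1}}$ for all $i$;
\item $\overline{m_i}\notin C$ whenever $0<i<n$ and $\varepsilon_{i+1}=-\varepsilon_i$.
\end{itemize}
This language is regular, since it is obtained by concatenating regular languages according to finite-state rules.

\smallskip
\emph{Each $g\in G$ has exactly one representative in $L$.}
We prove the same statement with $k_{n+1}$ set to any prescribed $k\in\{0,1\}$, by induction on the distance $n$ from $V$ to $gV$ in the Bass--Serre tree. Let $n\geq1$ and write $g=g_1t^{\varepsilon}v$ in reduced form, with $v\in V$. By Britton's lemma, any word \eqref{eq:word} representing $g$ has $n$ letters $t^{\pm1}$, with $\varepsilon_n=\varepsilon$ and $C\overline{m_n}=Cv$. If $\rho(v,k)=(h,k')$, this forces $m_n=m(v,k)$ and $k_n=k'$. The part of the word before $t^{\varepsilon_n}$ must then be the representative of $g_1h$ with prescribed label $k'$. Conversely, appending $t^\varepsilon m(v,k)$ to that representative gives a word of the required form for $g$. For $n=0$ the same argument forces $m_0=m(g,k)$, and then $w_C$ is determined.

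\smallskip
\emph{Fellow travelling.}
It suffices to compare the words for $g$ and $g'=gb$, where $b\in\{x,y,s,t\}^{\pm1}$. Suppose first that $b=t^{\pm1}$. After exchanging $g$ and $g'$, we can assume that $g'V$ is further from $V$ than $gV$ is. Since $\rho$ is the identity on $W$, the word for $g'$ is the word for $g$ followed by $b\,m(1,0)$.

Now let $b\in V$. Then $gV=g'V$, so the two words have the same $n$ and the same $\varepsilon_i$. We use primes for the data of $g'$. Let $h_i,h_i'\in G$ be the points at which the subpaths labelled $m_i,m_i'$ start. Both paths project to the same geodesic in the Bass--Serre tree, so $h_i^{-1}h_i'\in C$. Put
$$\delta_i=d_W\big((1,k_i),\ (h_i^{-1}h'_i,k_i')\big).$$
Let $g_i,g_i'$ be the points at which these subpaths end, and consider the vertices
$$\omega_i=(h_i^{-1}g_i,k_{i+1}),\qquad\omega'_i=(h_i^{-1}g'_i,k'_{i+1})$$
of $\Omega$. By construction and $C$-equivariance, we have $m_i=m(\omega_i)$, $m_i'=m(\omega_i')$ and $d_W(\rho\omega_i,\rho\omega_i')=\delta_i$.

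Since $g_n=g$ and $g_n'=g'$ are adjacent, $(*)$ bounds $\delta_n$ and $\big||m_n|-|m_n'|\big|$ by a uniform constant $D$. For $i<n$ we have $g_i=h_{i+1}t^{-\varepsilon_{i+1}}$, and likewise for $g_i'$. As $t$ centralises $C$, it follows that $g_i^{-1}g_i'=h_{i+1}^{-1}h'_{i+1}$, so that $d_\Omega(\omega_i,\omega_i')=\delta_{i+1}$. Now \eqref{eq:telescope} gives
$$\delta_0\leq\delta_1\leq\dots\leq\delta_n\leq D\qquad\text{and}\qquad\sum_{i<n}\big||m_i|-|m_i'|\big|\leq M\sum_{i<n}(\delta_{i+1}-\delta_i)\leq MD.$$
By the first inequality and $(*)$, the subpaths labelled $m_i$ and $m_i'$ fellow travel with a constant independent of $i$ and $g$. The reduced words $w_C,w_C'$ represent elements at distance at most $\delta_0\leq D$ in the free group $C$. So they also fellow travel uniformly, and their lengths differ by at most $D$. By the second inequality, corresponding subpaths start at times that differ by at most $(M+1)D$. Hence the two whole paths fellow travel with a uniform constant, and $L$ is an automatic structure.
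\end{proof}

\end{document}
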